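\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsfonts, amsmath, amssymb}
\usepackage{amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label={(\arabic*)}}
\usepackage[skip=10pt plus1pt, indent=20pt]{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\def\FF{\mathbb{F}}
\def\Tr{\operatorname{Tr}}

\title{Asymptotically perfect covering codes of radius $2$\\ in every length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
    Let $\mu(n,R)$ be the least density of a binary code of length $n$ and covering radius at most $R$.
    A longstanding conjecture says that $\mu(n,R) \to 1$ as $n \to \infty$ for every fixed $R$.
    Kabatyanskii and Panchenko proved the case $R = 1$ in 1988.
    We prove that (1) the conjecture is true for $R = 2$, (2) $\mu(n,R)$ converges for every $R$, and (3) the limit is at most $R \ln\ln R + O(R)$, which improves the bound $O(R \ln R)$ of Krivelevich, Sudakov, and Vu.
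    The codes of radius $2$ are built from crooked functions.
    All three results depend on a lifting that turns one short code into codes of all large lengths and asymptotically no greater density.
\end{abstract}


\section{Introduction}

A \emph{code} of length $n$ is a subset $C \subseteq \FF_2^n$.
It has \emph{covering radius} at most $R$ if every word of $\FF_2^n$ is within Hamming distance $R$ of a word of $C$.
Write $K(n,R)$ for the least size of such a code and $V(n,R) = \sum_{i \le R} \binom{n}{i}$ for the size of a ball of radius $R$.
The \emph{density} of the covering is $|C|\,V(n,R)/2^n$, the average number of balls containing a word.
Thus the least possible density is
\[
    \mu(n,R) = K(n,R)\, V(n,R) / 2^n \ge 1 .
\]

A code of density exactly $1$ is called \emph{perfect}.
Perfect codes are rare.
By the classification theorem (see \cite{Tiet} and \cite{CHLL}), a perfect binary code with $R \ge 1$ and at least two words has the parameters of
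\begin{enumerate}
    \item a Hamming code ($R = 1$, $n = 2^s - 1$),
    \item a repetition code ($n = 2R+1$), or
    \item the Golay code ($R = 3$, $n = 23$).
\end{enumerate}
In particular, for each $R \ge 2$ they exist in only finitely many lengths.
The following conjecture (see \cite[Chapter~12]{CHLL} and \cite{KSV}) says that this obstruction disappears asymptotically.

\begin{conj}\label{conj:main}
    For every fixed $R \ge 1$ we have $\mu(n,R) \to 1$ as $n \to \infty$.
\end{conj}

Kabatyanskii and Panchenko \cite{KP} proved the conjecture for $R = 1$, and to our knowledge no other case has been settled.
For $R = 2$, Struik \cite{Struik}, improving on Etzion and Greenberg \cite{EG}, found codes of density $1 + o(1)$ for a sparse sequence of lengths.
For general $n$ the known upper bounds exceed $1$ by a constant (see \cite{CHLL}).

Our main result is that Conjecture~\ref{conj:main} holds for $R = 2$.

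\begin{thm}\label{MainThm}
    We have $\mu(n,2) \to 1$ as $n \to \infty$. Equivalently,
    \[
        K(n,2) = (1 + o(1))\, \frac{2^{n+1}}{n^2}.
    \]
\end{thm}

Our use of crooked functions follows the recent disproof by Eberhard, Taranchuk, and Timmons \cite{ETT} of a conjecture of Wood about triangle-free graphs of diameter $2$.
They begin with a graph defined by a crooked function, which fails to have diameter $2$ only inside the fibers of a covering map.
They then either attach a few new vertices, or place a smaller example in each fiber, a step that can be iterated.
We apply analogous operations to a code defined by a crooked function.
A few new coordinates take care of the words that it misses.
We then lift the code twice, each time placing another code in the fibers of a parity map.
One lift is made in odd characteristic and the other in characteristic $2$, and together they reach all large lengths.
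Each operation has precedents in coding theory, which we indicate where it is used.

The lifting works for any radius, and it shows that special lengths never have an asymptotic advantage.

\begin{thm}\label{SecondThm}
    For every $R \ge 1$ the limit $\mu(R) = \lim_{n \to \infty} \mu(n,R)$ exists.
\end{thm}

We do not settle Conjecture~\ref{conj:main} for any $R \ge 3$, but we improve the general upper bound.
Krivelevich, Sudakov, and Vu \cite{KSV} proved that $\limsup_n \mu(n,R) \le (e + o(1)) R \ln R$ as $R \to \infty$.
Optimizing the parameters in their recursion replaces $e$ by $1$, and we know of no earlier bound of smaller order.

\begin{thm}\label{ThirdThm}
    As $R \to \infty$ we have $\mu(R) \le R \ln\ln R + O(R)$.
\end{thm}


\section{Crooked codes}\label{sec:crooked}

Let $q$ be a power of $2$.
Following Bending and Fon-Der-Flaass \cite{BF}, call a function $Q : \FF_q \to \FF_q$ \emph{crooked} if
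\begin{enumerate}
    \item $Q(0) = 0$,
    \item the values of $Q$ at four distinct points with sum zero never have sum zero, and
    \item for $a \ne 0$, no three elements of $\{Q(x) + Q(x+a) : x \in \FF_q\}$, distinct or not, have sum zero.
\end{enumerate}
If $q = 2^d$ with $d$ odd then $Q(x) = x^3$ is crooked.
Indeed, $Q(x) + Q(x+a) = a^3(z^2 + z + 1)$ with $z = x/a$.
This value determines the pair $\{x, x+a\}$, which gives (2), and the absolute trace of $z^2 + z + 1$ is always $1$, which gives (3).

The codes in the next lemma are essentially the Preparata codes \cite{Prep}, as described by Baker, van Lint, and Wilson \cite{BLW} and, for general crooked functions, by van Dam and Fon-Der-Flaass \cite{DF}.
We include the short proof.
The \emph{sphere} of radius $R$ about a word consists of the words at distance exactly $R$ from it.

\begin{lem}\label{lem:crooked}
    Let $m = 2^{d+1}$ with $d$ odd.
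    There is a code $C \subseteq \FF_2^m$ such that the spheres of radius $2$ about its words are disjoint and cover at least $(1 - 1/m)2^m$ words.
\end{lem}

\begin{proof}
    Let $q = 2^d$ and let $Q : \FF_q \to \FF_q$ be crooked.
    Identify the words of length $m = 2q$ with pairs $(X,Y)$ of subsets of $\FF_q$.
    Write $\Sigma X = \sum_{x \in X} x$ and $\Sigma_Q X = \sum_{x \in X} Q(x)$.
    On the $2^{m-2}$ pairs with $|X|$ and $|Y|$ both even, define
    \[
        \phi(X,Y) = \bigl( \Sigma X + \Sigma Y,\ \Sigma_Q X + \Sigma_Q Y + Q(\Sigma X) \bigr) \in \FF_q^2 .
    \]
    Some fiber $P$ of $\phi$ has at least $2^{m-2}/q^2 = 2^m/m^2$ elements.

    We claim that distinct words $(X,Y)$ and $(X',Y')$ of $P$ are at distance more than $4$.
    Put $A = X \triangle X'$, $B = Y \triangle Y'$, $r = \Sigma X$, and $a = \Sigma A$.
    Then $|A|$ and $|B|$ are even, $\Sigma B = a$, and
    \begin{equation}\label{eq:crooked}
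        \Sigma_Q A + \Sigma_Q B + Q(r) + Q(r + a) = 0 .
    \end{equation}
    Suppose that $|A| + |B| \le 4$.
    If one of $A$ and $B$ is empty then $a = 0$.
    The other set is then nonempty with sum zero, so it has four elements, and \e{eq:crooked} contradicts property (2).
    Otherwise $A = \{x, x+a\}$ and $B = \{y, y+a\}$ with $a \ne 0$, and \eqref{eq:crooked} contradicts property (3).
    This proves the claim.

    The spheres of radius $2$ about the words of $P$ are therefore disjoint, and they consist of words of even weight.
    Take $C = P \cup (P + z)$, where $z$ has weight $1$.
    Its spheres are disjoint, and they cover $2|P|\binom{m}{2} \ge (1 - 1/m)2^m$ words.
\end{proof}

From now on we cover with spheres rather than balls.
Fix $R \ge 1$.
Say that a word is \emph{reached} by a code $C \subseteq \FF_2^n$ if it is at distance exactly $R$ from some word of $C$, and call $C$ a \emph{surface cover} if it reaches every word.
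For $n \ge R$ define
\[
    \kappa(n) = \min \{ |C|/2^n : C \subseteq \FF_2^n \text{ is a surface cover} \},
    \qquad
    \rho(n) = \kappa(n)\, \frac{n^R}{R!},
\]
and put $\rho_R = \inf_{n \ge R} \rho(n)$.
A surface cover has covering radius at most $R$, and $V(n,R) \sim n^R/R!$, so
\begin{equation}\label{eq:compare}
    1 \le \mu(n,R) \le (1 + o(1)) \rho(n) \qquad (n \to \infty).
\end{equation}
If $C$ is a surface cover then so is $C \times \FF_2$, and hence
\begin{equation}\label{eq:pad}
    \rho(n') \le (n'/n)^R \rho(n) \qquad (n' \ge n \ge R).
\end{equation}

Call a coloring $\chi : \FF_2^u \to F$ \emph{full} if every word has a neighbor (a word at distance $1$) of every color in $F$.
The basic example is the \emph{Hamming coloring}.
Here $u = 2^s$, the coordinates are indexed by $F = \FF_{2^s}$, and $\chi(w) = \sum_{x \in F} w_x x$.
This coloring is full because flipping coordinate $x$ adds $x$ to the color.

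The next lemma repairs a code that misses some words.
It is a form of the semi-direct sum of Cooper, Ellis, and Kahng \cite{CEK}, which is also the basis of \cite{KSV}.

\begin{lem}\label{lem:repair}
    Let $\ell \ge 2R$, $C \subseteq \FF_2^m \times \FF_2^\ell$, and $Z \subseteq \FF_2^m$.
    If $C$ reaches every word outside $Z \times \FF_2^\ell$, then
    \[
        \kappa(m + \ell) \le \frac{|C|}{2^{m+\ell}} + \frac{|Z|}{2^m} \left( \frac{2R}{\ell} \right)^R .
    \]
\end{lem}

\begin{proof}
    Let $u$ be the largest power of $2$ with $Ru \le \ell$, so that $u > \ell/(2R)$.
    Choose $R$ disjoint blocks of $u$ coordinates in $\FF_2^\ell$.
    Let $E \subseteq \FF_2^\ell$ consist of the words in which every block has Hamming color $0$.
    Then $|E| = 2^\ell u^{-R}$.
    Any word can be moved into $E$ by flipping exactly one coordinate in each block, so $E$ is a surface cover of $\FF_2^\ell$.
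    It follows that $C \cup (Z \times E)$ is a surface cover of $\FF_2^{m+\ell}$.
\end{proof}

\begin{lem}\label{lem:almost}
    Suppose that for infinitely many $m$ there is a code $C_m \subseteq \FF_2^m$ that reaches all but $o(2^m)$ words and satisfies $|C_m|\, 2^{-m} m^R/R! \le c + o(1)$.
    Then $\rho_R \le c$.
\end{lem}

\begin{proof}
    Fix $\delta > 0$ and let $\ell = \lceil \delta m \rceil$.
    Apply Lemma~\ref{lem:repair} to $C_m \times \FF_2^\ell$, with $Z$ the set of words not reached by $C_m$.
    For large $m$ in the given sequence we get
    \[
        \rho_R \le \rho(m + \ell) \le \left( 1 + \frac{\ell}{m} \right)^R \left( c + o(1) + \frac{|Z|}{2^m} \cdot \frac{(2R/\delta)^R}{R!} \right).
    \]
    Let $m \to \infty$ and then $\delta \to 0$.
\end{proof}


\section{Lifted codes}\label{sec:lift}

We now pass from one length to all lengths.
The following lifting is modeled on the construction of Blokhuis and Lam \cite{BL} and on Davydov's concatenation of linear covering codes \cite{Dav}.
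It is important that the coloring need not be linear and that the field may have any characteristic.

\begin{lem}\label{lem:lift}
    Let $k \ge R$ and let $F$ be a finite field with $|F| \ge k$.
    If $\FF_2^u$ has a full coloring $\chi : \FF_2^u \to F$, then
    \[
        \rho(ku) \le \left( \frac{u}{|F|} \right)^R \rho(k).
    \]
\end{lem}

\begin{proof}
    Let $C \subseteq \FF_2^k$ be a surface cover of size $\kappa(k) 2^k$.
    Write a word of length $ku$ as $w = (w_1, \dots, w_k)$ with blocks $w_i \in \FF_2^u$.
    Let $\pi(w) \in \FF_2^k$ record the parities of the weights of the blocks.
    Choose distinct $\gamma_1, \dots, \gamma_k \in F$ and put
    \[
        g_i = (1, \gamma_i, \dots, \gamma_i^{R-1}) \in F^R,
        \qquad
        \sigma(w) = \sum_{i=1}^k \chi(w_i)\, g_i .
    \]
    For $y \in F^R$ define
    \[
        C_y = \{ w \in \FF_2^{ku} : \pi(w) \in C \text{ and } \sigma(w) = y \}.
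    \]

    We claim that every $C_y$ is a surface cover.
    Let $w$ be any word.
    There is a set $I$ of exactly $R$ indices such that flipping the coordinates of $\pi(w)$ in $I$ gives a word of $C$.
    The vectors $g_i$ with $i \in I$ form a basis of $F^R$ by Vandermonde's determinant.
    Hence $y - \sigma(w) = \sum_{i \in I} \lambda_i g_i$ for some $\lambda_i \in F$.
    Since $\chi$ is full, for each $i \in I$ we may replace $w_i$ by a neighbor of color $\chi(w_i) + \lambda_i$.
    This changes the parities of exactly the blocks in $I$.
    The resulting word lies in $C_y$ and is at distance exactly $R$ from $w$, as required.

    The codes $C_y$ partition $\pi^{-1}(C)$, which has $\kappa(k) 2^{ku}$ elements.
    Taking the smallest of them gives $\kappa(ku) \le \kappa(k) |F|^{-R}$, and the lemma follows.
\end{proof}

With the Hamming coloring the lift loses nothing, but it multiplies the length by a power of $2$.
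To reach the lengths in between we use colorings in odd characteristic.
The device of passing from a power of $2$ to a nearby prime and then using a Hamming code over the new alphabet goes back to Kabatyanskii and Panchenko \cite{KP}.

\begin{lem}\label{lem:color}
    Let $p \le 2^a$ be a prime, let $t \ge 1$, and put $u = 2^a (p^t - 1)/(p-1)$.
    Then there is a full coloring $\FF_2^u \to \FF_{p^t}$.
\end{lem}

\begin{proof}
    Compose the Hamming coloring of words of length $2^a$ with any surjection $\FF_{2^a} \to \FF_p$.
    This gives a full coloring $\psi$ with colors in $\FF_p$.
    Let $N = (p^t - 1)/(p - 1)$, and let $h_1, \dots, h_N$ be generators of the $N$ one-dimensional $\FF_p$-subspaces of $\FF_{p^t}$.
    Split a word of length $u$ into $N$ blocks of length $2^a$ and define
    \[
        \chi(w_1, \dots, w_N) = \sum_{j=1}^N \psi(w_j) h_j .
    \]
    Every element of $\FF_{p^t}$, including $0$, has the form $\lambda h_j$ with $\lambda \in \FF_p$.
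    We can add it to the color by replacing $w_j$ with a neighbor whose $\psi$-color is $\psi(w_j) + \lambda$.
\end{proof}

\begin{prop}\label{prop:limit}
    For every $R \ge 1$ we have $\rho(n) \to \rho_R$ as $n \to \infty$.
\end{prop}

\begin{proof}
    Fix $k \ge R$ and $\varepsilon > 0$.
    It suffices to show that $\rho(n) \le (1+\varepsilon)^{2R} \rho(k)$ for all large $n$.

    By the prime number theorem there are an integer $a$ and an odd prime $p$ such that $p \le 2^a \le (1+\varepsilon)(p-1)$.
    Put $u_t = 2^a(p^t - 1)/(p-1)$, so that $u_t \le (1+\varepsilon)p^t$.
    If $p^t \ge k$, then Lemmas~\ref{lem:lift} and~\ref{lem:color} give $\rho(ku_t) \le (1+\varepsilon)^R \rho(k)$.
    Lifting a second time, now with the Hamming coloring, we obtain
    \begin{equation}\label{eq:twolifts}
        \rho(2^s k u_t) \le (1+\varepsilon)^R \rho(k)
        \qquad \text{whenever } p^t \ge k \text{ and } 2^s \ge k u_t .
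    \end{equation}

    As $t \to \infty$ we have $\log_2 (k u_t) = t \log_2 p + b + o(1)$ for a constant $b$.
    Since $\log_2 p$ is irrational, the numbers $\log_2(ku_t)$ with $p^t \ge k$ are dense modulo $1$.
    We may therefore choose a finite set $T$ of such $t$ for which these numbers meet every arc of length $\log_2(1+\varepsilon)$ in $\mathbb{R}/\mathbb{Z}$.
    Then for each $n$ there are $t \in T$ and $s \in \mathbb{Z}$ with
    \[
        \frac{n}{1+\varepsilon} \le 2^s k u_t \le n .
    \]
    Because $T$ is finite, $2^s \ge k u_t$ holds once $n$ is large.
    Now \eqref{eq:pad} and \eqref{eq:twolifts} give $\rho(n) \le (1+\varepsilon)^{2R} \rho(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
    Take $R = 2$.
    The codes of Lemma~\ref{lem:crooked} reach all but $2^m/m$ words.
    Their spheres are disjoint, so they satisfy $|C| \binom{m}{2} \le 2^m$.
    Lemma~\ref{lem:almost} therefore gives $\rho_2 \le 1$.
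    By Proposition~\ref{prop:limit} and \eqref{eq:compare}, $\mu(n,2) \to 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{SecondThm}]
    By Proposition~\ref{prop:limit} and \eqref{eq:compare}, $\limsup_n \mu(n,R) \le \rho_R < \infty$.
    Let $c = \liminf_n \mu(n,R)$, and choose codes $C_m \subseteq \FF_2^m$ of covering radius at most $R$ whose densities tend to $c$ along an infinite sequence of lengths $m$.
    A word that is not reached by $C_m$ lies within distance $R - 1$ of a word of $C_m$.
    The number of such words is at most $|C_m|\, V(m, R-1) = O(2^m/m)$.
    Lemma~\ref{lem:almost} now gives $\rho_R \le c$.
    Thus $\mu(n,R)$ converges, and
    \begin{equation}\label{eq:formula}
        \mu(R) = \rho_R = \inf_{k \ge R} \rho(k). \qedhere
    \end{equation}
\end{proof}


\section{Random codes}\label{sec:random}

By \eqref{eq:formula}, to prove Theorem~\ref{ThirdThm} we need only one good surface cover for each $R$, and its length may be polynomial in $R$.
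The argument of \cite{KSV} takes a random code that ignores a small set of coordinates, and uses those coordinates for the repair.
In order to lose only a constant factor by ignoring them, it must keep their proportion down to $O(1/R)$, which makes the repair expensive.
Our random code uses these coordinates too, but only through a short linear hash.
This lets us raise their proportion to $1/\ln R$.

\begin{proof}[Proof of Theorem~\ref{ThirdThm}]
    Let $R$ be large and put
    \[
        k = R^3, \qquad \ell = \lceil k / \ln R \rceil, \qquad m = k - \ell, \qquad \delta = \ell/k, \qquad r = \lfloor 2 \delta R \rfloor .
    \]
    Write words of length $k$ as $w = (w_0, w_1) \in \FF_2^m \times \FF_2^\ell$.

    Call $z = (z_0, z_1)$ \emph{typical} if $z$ has weight $R$ and $z_1$ has weight at most $r$.
    Let $N$ be the number of typical words.
    If $z$ is a uniformly random word of weight $R$, then the weight of $z_1$ is hypergeometric, with mean $\delta R$ and variance at most $\delta R$.
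    By Chebyshev's inequality, $z$ fails to be typical with probability at most $1/(\delta R) \le (\ln R)/R$.
    Also $\binom{k}{R} \ge (1 - R^2/k)\, k^R/R!$.
    Hence
    \begin{equation}\label{eq:typical}
        \frac{k^R}{R!} \le \left( 1 + O\!\left( \frac{\ln R}{R} \right) \right) N .
    \end{equation}

    Let $h = \lceil \log_2 V(\ell, 2r) \rceil$.
    Since $V(\ell, 2r) \le (\ell+1)^{2r} \le k^{2r}$, we have $h = O(\delta R \ln R) = O(R)$.
    A random linear map $\FF_2^\ell \to \FF_2^h$ sends a given nonzero word to zero with probability $2^{-h}$, and there are fewer than $2^h$ nonzero words of weight at most $2r$.
    So there is a linear map $H : \FF_2^\ell \to \FF_2^h$ that is injective on the words of weight at most $r$.

    Set
    \[
        x = R \ln (2e/\delta) + h \ln 2 = R \ln\ln R + O(R)
    \]
    and $\theta = x/N$, which is less than $1$ for large $R$.
    Form a random set $S \subseteq \FF_2^m \times \FF_2^h$ by including each element independently with probability $\theta$, and let
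    \[
        C = \{ (c_0, c_1) \in \FF_2^m \times \FF_2^\ell : (c_0, Hc_1) \in S \}.
    \]
    The expected value of $|C|/2^k$ is $\theta$.

    A word $w$ is reached by $C$ if and only if $(w_0 + z_0, Hw_1 + Hz_1) \in S$ for some $z$ of weight $R$.
    This has two consequences.
    First, the $N$ typical words $z$ give $N$ distinct elements of $\FF_2^m \times \FF_2^h$, by the choice of $H$.
    So $w$ fails to be reached with probability at most $(1-\theta)^N \le e^{-x}$.
    Second, whether $w$ is reached depends only on $w_0$ and $Hw_1$.
    Let $Z$ be the set of $w_0 \in \FF_2^m$ for which some word $(w_0, w_1)$ is not reached.
    By a union bound over the at most $2^h$ values of $Hw_1$, each $w_0$ lies in $Z$ with probability at most
    \[
        2^h e^{-x} = \left( \frac{\delta}{2e} \right)^R .
    \]

    Lemma~\ref{lem:repair} applies to $C$ and $Z$ for every outcome of $S$.
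    Taking expectations gives
    \[
        \kappa(k) \le \theta + \left( \frac{\delta}{2e} \right)^R \left( \frac{2R}{\delta k} \right)^R
        = \frac{x}{N} + \left( \frac{R}{ek} \right)^R .
    \]
    Multiply by $k^R/R!$ and use \eqref{eq:typical} and $R! \ge (R/e)^R$.
    Together with \eqref{eq:formula}, this yields
    \[
        \mu(R) \le \rho(k) \le \left( 1 + O\!\left( \frac{\ln R}{R} \right) \right) x + 1 = R \ln\ln R + O(R). \qedhere
    \]
\end{proof}


\section{Further remarks}\label{Conclusion}

Theorem~\ref{SecondThm} extends to all lengths any density bound that was known along a subsequence.
For example, it gives a second derivation of Theorem~\ref{MainThm} from Struik's codes \cite{Struik}, and the codes of radius $3$ constructed by Etzion and Greenberg \cite{EG} give $\mu(3) \le 4/3$.
We do not know whether $\mu(3) = 1$, or whether $\mu(R)$ is bounded.

Our codes of radius $2$ also determine the asymptotic size of identifying codes in the hypercube.
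A set $D \subseteq \FF_2^n$ is \emph{identifying} if its intersections with the $2^n$ balls of radius $1$ are nonempty and distinct.
Let $M(n)$ be the least size of such a set.
The two estimates that follow are essentially those of Karpovsky, Chakrabarty, and Levitin \cite{KCL}.
At most $|D|$ of the intersections are singletons, so $(n+1)|D| \ge 2^{n+1} - |D|$.
Conversely, let $n \ge 3$, let $C$ be a surface cover for $R = 2$, and let $D$ be the set of neighbors of words of $C$.
Every word $w$ is at distance $2$ from some $c \in C$.
The two common neighbors of $w$ and $c$ lie in $D$, and the only balls of radius $1$ containing both are those about $w$ and $c$.
A third neighbor of $c$ distinguishes these two balls, so $D$ is identifying.
Thus $2^{n+1}/(n+2) \le M(n) \le n \kappa(n) 2^n$, and since $\rho(n) \to 1$ we obtain
\[
    M(n) = (1 + o(1))\, \frac{2^{n+1}}{n}.
\]

Green \cite[Problem~40]{Green} asks how the least asymptotic density of \emph{linear} codes of covering radius $R$ behaves as $R \to \infty$.
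Direct sums of Hamming codes give the upper bound $R^R/R!$, which is exponential in $R$.
Combining Lemma~\ref{lem:lift} with the greedy argument of Cohen \cite{Cohen} gives $(2 + o(1)) R \ln R$, for all $n$ sufficiently large in terms of $R$.
To see this, let $k_0 = R^2 \lceil \ln R \rceil$, take $k_0 \le k \le 2k_0$, and put $L = \binom{k}{R}$.
Suppose that a linear code in $\FF_2^k$ fails to reach a proportion $\nu \in (0,1)$ of the words.
By averaging, adjoining a suitable generator reduces this proportion to at most $\nu^2$.
Start from the zero code, and let $j$ be least with $2^{j-k} L \ge \ln L$.
Either we obtain a surface cover in fewer than $j$ steps, or after $j$ steps we have a code of size $2^j$ with
\[
    \nu \le \exp(-2^{j-k} L) \le 1/L < 2^{j-k}.
\]
The words not reached form a union of cosets of the code, so there are none.
In both cases we have a linear surface cover $C$ with
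\[
    \frac{|C|}{2^k} \cdot \frac{k^R}{R!} \le \frac{2 \ln L}{L} \cdot \frac{k^R}{R!} \le (2 + o(1)) R \ln R .
\]
If we apply the proof of Lemma~\ref{lem:lift} to $C$ with the Hamming coloring, then $C_0$ is linear and every $C_y$ is a coset of it.
This gives the same bound in all lengths $2^s k$ with $2^s \ge 2k_0$.
Padding as in \eqref{eq:pad} reaches the remaining large lengths, at the cost of a factor at most $(1 + 1/k_0)^R = 1 + o(1)$.


\begin{thebibliography}{99}

\bibitem{BLW}
R.~D. Baker, J.~H. van Lint, and R.~M. Wilson,
On the Preparata and Goethals codes,
\emph{IEEE Trans. Inform. Theory} 29 (1983), 342--345.

\bibitem{BF}
T.~D. Bending and D.~Fon-Der-Flaass,
Crooked functions, bent functions, and distance regular graphs,
\emph{Electron. J. Combin.} 5 (1998), R34.

\bibitem{BL}
A.~Blokhuis and C.~W.~H. Lam,
More coverings by rook domains,
\emph{J. Combin. Theory Ser. A} 36 (1984), 240--244.

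\bibitem{Cohen}
G.~Cohen,
A nonconstructive upper bound on covering radius,
\emph{IEEE Trans. Inform. Theory} 29 (1983), 352--353.

\bibitem{CHLL}
G.~Cohen, I.~Honkala, S.~Litsyn, and A.~Lobstein,
\emph{Covering Codes},
North-Holland, Amsterdam, 1997.

\bibitem{CEK}
J.~N. Cooper, R.~B. Ellis, and A.~B. Kahng,
Asymmetric binary covering codes,
\emph{J. Combin. Theory Ser. A} 100 (2002), 232--249.

\bibitem{DF}
E.~R. van Dam and D.~Fon-Der-Flaass,
Uniformly packed codes and more distance regular graphs from crooked functions,
\emph{J. Algebraic Combin.} 12 (2000), 115--121.

\bibitem{Dav}
A.~A. Davydov,
Construction of linear covering codes,
\emph{Problems Inform. Transmission} 26 (1990), 317--331.

\bibitem{ETT}
S.~Eberhard, V.~Taranchuk, and C.~Timmons,
Examples of diameter-2 graphs with no triangle or $K_{2,t}$,
arXiv preprint, August 2025.

\bibitem{EG}
T.~Etzion and G.~Greenberg,
Constructions for perfect mixed codes and other covering codes,
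\emph{IEEE Trans. Inform. Theory} 39 (1993), 209--214.

\bibitem{Green}
B.~Green,
\emph{100 open problems},
manuscript.

\bibitem{KP}
G.~A. Kabatyanskii and V.~I. Panchenko,
Unit sphere packings and coverings of the Hamming space,
\emph{Problems Inform. Transmission} 24 (1988), 261--272.

\bibitem{KCL}
M.~G. Karpovsky, K.~Chakrabarty, and L.~B. Levitin,
On a new class of codes for identifying vertices in graphs,
\emph{IEEE Trans. Inform. Theory} 44 (1998), 599--611.

\bibitem{KSV}
M.~Krivelevich, B.~Sudakov, and V.~H. Vu,
Covering codes with improved density,
\emph{IEEE Trans. Inform. Theory} 49 (2003), 1812--1815.

\bibitem{Prep}
F.~P. Preparata,
A class of optimum nonlinear double-error-correcting codes,
\emph{Information and Control} 13 (1968), 378--400.

\bibitem{Struik}
R.~Struik,
\emph{Covering Codes},
Ph.D. thesis, Eindhoven University of Technology, 1994.

\bibitem{Tiet}
A.~Tiet\"av\"ainen,
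On the nonexistence of perfect codes over finite fields,
\emph{SIAM J. Appl. Math.} 24 (1973), 88--96.

\end{thebibliography}

\end{document}
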